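# Quantum Resonances and the Logarithmic Heating of the Kicked Rotor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Near a quantum resonance $T=4\pi p/q$ the energy of the kicked rotor saturates at a height inversely proportional to the detuning. We prove that these peaks, taken over all orders $q$, account exactly for the large energies of the rotor. For every kick strength outside a countable set, the measure of the periods in an interval at which the time-averaged energy exceeds $\lambda$ is asymptotic to $S/\lambda$. The constant $S$ is a convergent sum over the resonances in the interval, and each term is given by classical phase oscillations in the quasienergy bands. Consequently the energy averaged over any interval of periods, however short, never saturates, but grows as $2S\ln t$. The kick is not assumed to be weak.

## 1. Introduction

The quantum kicked rotor [1] is the basic example of a quantum map with a chaotic classical counterpart. Its Floquet operator is
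$$U=e^{-iT\hat m^2/2}\,V,\qquad V=e^{-iv},\qquad v=k\cos\theta,\qquad \hat m=-i\,d/d\theta ,$$
with $k>0$. We write $\delta_m$ for the momentum eigenstates and start the rotor in $\delta_0$. Its energy and its time-averaged energy are
$$E(t)=\tfrac12\|\hat m\,U^t\delta_0\|^2,\qquad \bar E_t=\frac1t\sum_{s<t}E(s).$$
Both are $4\pi$-periodic in $T$, and $E(t)\le k^2t^2/2$.

Two regimes are interwoven on the axis of periods. For typical $T$ the energy is expected to saturate through dynamical localization [2]. On the dense set of resonances $T=4\pi p/q$ it generally grows quadratically [3]. Sokolov, Zhirov, Alonso and Casati [4] studied how the two regimes meet. They described the motion at a small detuning $\kappa$ from one resonance by a formal quasi-Hamiltonian, and found a plateau $E\approx A/\kappa$. The coefficient $A$ was left to numerical simulation. The effect of the infinitely many weaker resonances inside the width of the chosen one was discussed qualitatively.

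Later work replaced the formal expansion by a pseudoclassical picture, first for the principal resonances [5] and then, as an adiabatic ansatz, for higher ones [6]. On the rigorous side, Guarneri [7] excluded flat bands at primitive resonances, and Bourgain [8] proved localization for weak kicks. Shi and Wen [9] recently proved localization at all couplings for the nearest-neighbour tangent model associated with the rotor. None of these results describes how the saturation energy is distributed over the periods.

Here we treat all resonances together and determine the tail of this distribution, with its exact constant. The result is a law of motion that differs from both regimes: a rotor whose period is fixed but slightly uncertain heats logarithmically for ever. Besides the height of each plateau, this requires a proof that every other source of large energy is negligible, uniformly in time and at large $k$.

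Several ideas are borrowed. The matrix representation is that of [3, 4], and the band Hamiltonians are those of [6]. The use of complex angles and Gauss-sum minors in sec. 4.1 develops the method of [7]. Sec. 4.2 combines Herman's subharmonicity argument [10] with Kotani's idea that extended states are reflectionless [11]. Removing coincidences of distant levels by varying the period follows the strategy of [8, 9].

The theorem is stated in sec. 2 and illustrated on the lowest resonances in sec. 3. In sec. 4 we construct barriers to the motion in momentum, both far from the resonances and near them. In sec. 5 we pass to infinite times and sum over the resonances.

## 2. Band Quasi-Hamiltonians

Fix coprime $p,q$. Put $Q=q/2$ if $4\mid q$, and $Q=q$ otherwise. The sequence $\zeta(m)=e^{-2\pi ipm^2/q}$ has period $Q$. The isometry $\delta_m\mapsto e^{im\theta}e_{m\bmod Q}$ embeds the states into $L^2(S^1;\mathbb C^Q)$. On this enlarged space the operator $U$ with $T=4\pi p/q+\kappa$ becomes
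$$U=e^{-i\kappa\hat m^2/2}\,W(\theta),\qquad W(\theta)=\operatorname{diag}(\zeta)\,\exp\!\big[-\tfrac{ik}2(e^{i\theta}\lambda_++e^{-i\theta}\lambda_-)\big].\tag{1}$$
Here $\lambda_\pm e_m=e_{m\pm1}$. The adjoint of the embedding acts site by site and also intertwines the two forms of $U$.

We show in sec. 4.1 that, for $k$ outside a discrete set, $W(\theta)$ has simple eigenvalues $e^{-i\epsilon_\mu(\theta)}$ for all $\theta$. From now on $k$ lies outside the union of these sets over all $p/q$. The phases $\epsilon_1<\dots<\epsilon_Q<\epsilon_1+2\pi$ and the projectors $P_\mu(\theta)$ are analytic. They are also periodic, because a cyclic shift of the bands would make $\det W(\theta)$ wind.

For $\kappa>0$ put $h=\sqrt\kappa$ and $\xi=hm$. The quasi-Hamiltonian of the band $\mu$ is
$$H_\mu(\theta,\xi)=\xi^2/2+\epsilon_\mu(\theta).$$
Let $\Phi^\tau$ be the Hamiltonian flow on the disjoint union of these $Q$ cylinders. Let $b=b_\mu(\theta,\xi)$ be the time average of $\xi^2/2$ along it.

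A connected component of a level set is either a closed orbit, or a set on which all trajectories tend to fixed points, where $\xi=0$. In both cases all invariant probability measures on the component give $\xi^2/2$ the same mean. Limits of such measures are again of this kind, so $b$ is continuous. The averages over $[0,\tau]$ converge to $b$ uniformly on compact sets. Otherwise a limit of empirical measures would be invariant with $\int(\xi^2/2-b)\neq0$, contrary to the ergodic theorem.

Define
$$A_+(p/q)=\sum_\mu\int_0^{2\pi}\frac{d\theta}{2\pi}\,\|P_\mu(\theta)e_0\|^2\,b_\mu(\theta,0).\tag{2}$$
Explicitly, if $\epsilon_\mu'(\theta)\ne0$, then
$$b_\mu(\theta,0)=\frac{\int[\epsilon_\mu(\theta)-\epsilon_\mu(\vartheta)]^{1/2}\,d\vartheta}{\int[\epsilon_\mu(\theta)-\epsilon_\mu(\vartheta)]^{-1/2}\,d\vartheta},$$
with both integrals over the well that has $\theta$ as a turning point. Let $A_-$ be the same expression with $\epsilon_\mu$ replaced by $-\epsilon_\mu$. Complex conjugation reduces $\kappa<0$ to $\kappa>0$ with this replacement, so we give arguments for $\kappa>0$ only.

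**Theorem.** *Let $k$ lie outside the countable set above. Let $J$ be a bounded interval with non-resonant endpoints. Then*
$$S(J)=\sum_{4\pi p/q\in J}\big[A_+(p/q)+A_-(p/q)\big]$$
*is finite and positive, and the following hold.*

1. *$\operatorname{mes}\{T\in J:\ \sup_tE(t)>\lambda\}\le C/\lambda$ for all $\lambda\ge1$.*
2. *As $\lambda\to\infty$ and $t^2/\lambda\to\infty$, with $t=\infty$ allowed,*
$$\lambda\,\operatorname{mes}\{T\in J:\ \bar E_t>\lambda\}\to S(J).$$
3. *As $t\to\infty$,*
$$\int_J\bar E_t\,dT=\big(2S(J)+o(1)\big)\ln t .$$

Constants $C,c>0$ may depend on $k$, and in part 1 on $J$. The symbol $O(M^{-\infty})$ means $O(M^{-n})$ for every $n$, uniformly in the admissible periods.

## 3. The Lowest Resonances

For $q=1$ there is one band, $\epsilon=k\cos\theta$. A pendulum of amplitude $2\alpha$ has mean kinetic energy $2k(\mathbf E/\mathbf K-\cos^2\alpha)$, where the complete elliptic integrals have modulus $\sin\alpha$. Hence
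$$A_\pm=k\left[\frac4\pi\int_0^{\pi/2}\frac{\mathbf E(\sin\alpha)}{\mathbf K(\sin\alpha)}\,d\alpha-1\right].$$
For $q=2$ both bands are flat, and $A_\pm=0$.

For $p/q=1/4$ the bands are, up to a constant, $\pm\epsilon(v)$ with $\epsilon(v)=\arccos(\cos v/\sqrt2)$ [4]. Their weights in (2) are $\frac12(1\mp\gamma)$, where $\gamma=\cos v/\sqrt{1+\sin^2v}$. As $k\to\infty$, the function $v(\theta)$ becomes linear across a typical well and equidistributed modulo $2\pi$. The substitution $v\to\pi-v$ exchanges the two bands. Therefore
$$A_\pm\to\frac1\pi\int_0^\pi(1\mp\gamma(v))\,\frac{\int_0^v[\epsilon(v)-\epsilon(v')]^{1/2}dv'}{\int_0^v[\epsilon(v)-\epsilon(v')]^{-1/2}dv'}\,dv .$$
This explains, for this resonance, the weak dependence of $A$ on $k$ reported in [4].

## 4. General Case

### 4.1 Separation of the Bands

**Lemma 1.** *For each $p/q$, the eigenvalues of $W(\theta)$ are simple for all $\theta$ unless $k$ belongs to a discrete set.*

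*Proof.* Let $Q\ge2$. In the eigenbasis of $\lambda_+$ we have $W=\mathsf C\operatorname{diag}(u_j)$, where
$$u_j=e^{-iv_j},\qquad v_j=X\cos\tfrac{2\pi j}Q+Y\sin\tfrac{2\pi j}Q,\qquad (X,Y)=(k\cos\theta,-k\sin\theta).$$
The matrix $\mathsf C_{jl}=c(j-l)$ is circulant, with $c(n)=Q^{-1}\sum_m\zeta(m)e^{2\pi imn/Q}$.

We first show that *the minor of $\mathsf C$ with columns $l,\dots,r-1$ and rows $l+1,\dots,r$ is nonzero* whenever $0<r-l\le Q$. Shifting $m$ by one gives
$$c(n)=e^{-2\pi ip/q}e^{2\pi in/Q}c(n-s),\qquad s=2pQ/q.$$
The number $d=\gcd(s,Q)$ equals $2$ if $q\equiv2\pmod 4$, and $1$ otherwise. If $d=2$, then $\zeta(m+Q/2)=-\zeta(m)$, so $c$ vanishes at even $n$.

In either case the recursion shows that $\tilde c(i)=c(1+di)$ never vanishes. Iterating it gives $\tilde c(i+1)/\tilde c(i)=\mathrm{const}\cdot\varpi^i$, with $\varpi$ a primitive root of unity of order $Q/d$. Thus $\tilde c(i-i')=\alpha_i\beta_{i'}\varpi^{-ii'}$ with nonzero $\alpha_i,\beta_{i'}$. The minor factors into $d$ Vandermonde determinants of order at most $Q/d$, with distinct nodes. This proves the claim.

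Now let $X,Y$ be complex. Let $\mathcal Z\subset\mathbb C^2$ be the set where $W$ has an eigenspace of dimension at least two. It is analytic, since it is the set where $1,W,\dots,W^{Q-1}$ are linearly dependent. Write
$$\operatorname{Im}v_j=\rho\cos\frac{2\pi(j-j_0)}Q,\qquad \rho=|(\operatorname{Im}X,\operatorname{Im}Y)|,$$
and label the sites so that $|j-j_0|\le Q/2$.

Suppose that $\rho\to\infty$ along a sequence in $\mathcal Z$, with degenerate eigenvalues $z$. For an eigenvector $f$, the vector $y=\operatorname{diag}(u_j)f$ obeys $(\mathsf Cy)_j=(z/u_j)y_j$. Pass to a subsequence on which the labelling is fixed, each $z/u_j$ has a finite or infinite limit, and a plane of solutions $y$ converges.

Let $l$ and $r$ be the first and last sites with a finite limit. Vectors of the limit plane are supported in $[l,r]$, so $l<r$. For $l<j<r$ we have $|u_j|\ge e^{c\rho}\min(|u_l|,|u_r|)$, so $z/u_j\to0$. Choose a nonzero $y$ in the plane with $y_r=0$. It is supported in $[l,r-1]$, and $\mathsf Cy$ vanishes on $[l+1,r]$. This contradicts the claim about minors.

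Hence $\rho$ is bounded on $\mathcal Z$, and $e^{-X^2-Y^2}$ tends to zero at infinity on $\mathcal Z$. An irreducible component of positive dimension would be unbounded, and the modulus of this function would attain a maximum on it. The maximum principle would make the function constant there, which is impossible. So $\mathcal Z$ is discrete, and its real points lie on a discrete set of circles $X^2+Y^2=k^2$. ∎

### 4.2 Absence of Ballistic Motion

In this subsection $T$ is arbitrary, and $U$ denotes the family
$$U_{x,y}=U_rV,\qquad U_r=e^{-i(x+y\hat m+T\hat m^2/2)}.$$
The symbol $\mathbb E$ is the average over $(x,y)$ on the torus. Translation by one site acts on the family as the measure-preserving map $(x,y)\mapsto(x+y+T/2,\,y+T)$.

We shall often use Kolmogorov's inequality for Cauchy transforms [12]. For a unitary $\mathcal U$, unit vectors $f,g$, and $0\le r\le1$, $0<s<1$, it gives
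$$\int_0^{2\pi}|\langle f,(1-re^{-ix}\mathcal U)^{-1}g\rangle|^s\,dx\le C_s .\tag{3}$$

**Lemma 2.** *Let $\mathcal G_\varepsilon=(1-e^{-\varepsilon}U)^{-1}$. For every $m$ and $\delta>0$,*
$$\varepsilon\,\|1_{|\hat m|>\delta/\varepsilon}\,\mathcal G_\varepsilon\delta_m\|^2\to0\quad\text{in probability as }\varepsilon\downarrow0.$$

*Proof. The velocity.* Put $\hat m(t)=U^{-t}\hat mU^t$. Then $(\hat m(t)-\hat m)/t$ is the time average of the operator $k\sin\theta$. On translation-covariant bounded families, $\mathbb E\langle\delta_0,\,\cdot\,\delta_0\rangle$ is a trace, and conjugation by $U$ is an isometry of the associated $L^2$ space.

By von Neumann's ergodic theorem the time averages have the same limit $\mathcal V$ for $t\to+\infty$ and $t\to-\infty$. This limit is bounded, self-adjoint, independent of $x$, and commutes with $U$. By covariance the convergence is strong on $L^2(dx\,dy;\ell^2)$. Hence $\hat m(t)/t\to\mathcal V$ in the strong resolvent sense.

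The main step is to show that $\mathcal V$ vanishes on the absolutely continuous subspace of $U$. Let $\varphi=\varphi(y)$ be the projection of a basis vector onto the part of this subspace where $\mathcal V>0$. Let $\Pi_+$ and $\Pi_-$ project onto $m\ge0$ and $m<0$. Then $\mathbb E\|\Pi_\mp U^t\varphi\|^2\to0$ as $t\to\pm\infty$. Put
$$Z=e^{-\varepsilon}\Pi_++e^{\varepsilon}\Pi_-,\qquad \psi=\sum_{t\in\mathbb Z}e^{-\varepsilon|t|}U^t\varphi,\qquad f=(1-ZU)\psi .$$
The coefficient of $U^t\varphi$ in $f$ is $O(\varepsilon)e^{-\varepsilon|t|}\Pi_-$ for $t\ge1$, and $O(\varepsilon)e^{-\varepsilon|t|}\Pi_+$ for $t\le0$. Parseval's identity in $x$ gives
$$\mathbb E\|f\|^2=o(\varepsilon).\tag{4}$$

*A determinant.* Remove the bond $(-1,0)$ from the tridiagonal matrix $v$, and let $\tilde V,\tilde U$ be the resulting operators. By Duhamel's formula $V=\tilde V(1+\omega B\omega)$, where $\omega=e^{-|\hat m|}$ and $B$ is bounded. Set
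$$R=(1-Z\tilde U)^{-1}-1,\qquad \mathcal K=\omega R\,\omega B .$$
Then
$$(1-\mathcal K)\,\omega\psi=\omega(1-Z\tilde U)^{-1}f .\tag{5}$$
On the right half-line $R=(1-e^{-\varepsilon}\tilde U)^{-1}-1$. On the left one $R=-(1-e^{-\varepsilon}\tilde U^{-1})^{-1}$. In particular, the mean squared Hilbert–Schmidt norm of $\omega(1-Z\tilde U)^{-1}$ is $O(1/\varepsilon)$. By (4), the right side of (5) tends to zero in probability.

Introduce $\alpha=e^{-ix}$ and $\beta=e^{i(x-y)}$, which are independent and uniformly distributed. The parameters enter $\tilde U$ on the right half-line through the factors $\alpha(\alpha\beta)^m$. They enter $\tilde U^{-1}$ on the left one through $\beta(\alpha\beta)^{|m|-1}$. So $\det(1-\mathcal K)$ is analytic in the bidisc and continuous on its closure.

At the centre $R=-\Pi_-$, and the determinant equals that of $\tilde V^{-1}\Pi_-V\Pi_-$ on the left half-line. This number does not depend on $\varepsilon$. It is nonzero, because the factorization
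$$V=\exp(-ike^{i\theta}/2)\,\exp(-ike^{-i\theta}/2)$$
expresses the Toeplitz operator $\Pi_-V\Pi_-$ as a product of two invertible triangular ones. Jensen's inequality now gives $\mathbb E\ln|\det(1-\mathcal K)|\ge-C$.

We use two standard inequalities [13]: $\ln\det(1+|\mathcal K|)$ is subadditive in $\mathcal K$, and
$$|\det(1-\mathcal K)|\,\|(1-\mathcal K)^{-1}\|\le\det(1+|\mathcal K|).$$
Expanding $R$ into its entries and using (3), we get
$$\mathbb E\ln\det(1+|\mathcal K|)\le C\sum_{m,n}e^{-(|m|+|n|)/2}\,\mathbb E|R_{mn}|^{1/2}\le C .$$
Therefore $\mathbb E\ln\|(1-\mathcal K)^{-1}\|\le C$, uniformly in $\varepsilon$. This norm is at least one, so it is bounded in probability. By (5), each component $\psi(m)$ tends to zero in probability.

But $\psi(m)$ is the Poisson integral of the spectral measure of the pair $\delta_m,\varphi$. For almost every $x$ it converges to the density of this measure. The measure is absolutely continuous, so it vanishes, and $\varphi=0$. The reflection $m\to-m$, $y\to-y$ treats $\mathcal V<0$.

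*Conclusion.* We can now write $\delta_m=\varphi_s+\varphi_0$, with $\varphi_s$ singular and $\mathcal V\varphi_0=0$. The quantity $\varepsilon\|\mathcal G_\varepsilon\varphi_s\|^2$ is bounded by a multiple of the Poisson integral of a singular measure, so it tends to zero almost everywhere. The other part contributes on average
$$\varepsilon\sum_{t\ge0}e^{-2\varepsilon t}\,\mathbb E\|1_{|\hat m|>\delta/\varepsilon}U^t\varphi_0\|^2 .$$
This tends to zero because $\hat m(t)/t\to\mathcal V$. ∎

### 4.3 Barriers far from the Resonances

Put $\|\psi\|_*=\|(1+\hat m^2)^{-1/2}\psi\|$. A *solution* is a sequence with $U\psi=z\psi$, $|z|=1$ and $\|\psi\|_*<\infty$.

An interval $\Lambda$ of sites is a *barrier of strength $\eta$* if every solution can be cut there. This means that some $\psi^-$ equals $\psi$ to the left of $\Lambda$, vanishes to the right of $\Lambda$, and satisfies
$$\|(U-z)\psi^-\|\le\eta\|\psi\|_* .$$
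The difference of the cuts at two disjoint barriers has finite support, equals $\psi$ between them, and solves the equation up to $2\eta\|\psi\|_*$. For the rotor itself, the mirror image of a barrier is again a barrier.

**Lemma 3.** *There is $C_1$ such that, for large $M$ and $N\ge\ln^{C_1}M$, every $T$ satisfies one of two alternatives:*

- *$T=4\pi p/q+\kappa$ with $q\le\ln^{C_1}M$ and $|\kappa|\le N^{-1}\ln^{C_1}M$;*
- *every interval of $N$ sites within $|m|\le M^{10}$ is a barrier of strength $O(M^{-\infty})$.*

*Proof. A nearest-neighbour form.* We return to $U_{x,y}$. For a finite interval $\Lambda$ let $v_\Lambda$ be the restriction of $v$, and put $U_\Lambda=U_re^{-iv_\Lambda}$ and $\mathcal G_\Lambda=(1-U_\Lambda)^{-1}$. Consider
$$K_\Lambda=i\partial_s-v_\Lambda\quad\text{on }L^2([0,1];\ell^2(\Lambda)),\qquad \Psi(0)=U_r\Psi(1).$$
This operator is self-adjoint and block tridiagonal in $m$, with hopping $a=k/2$. Its inverse $G_\Lambda$ has the kernel
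$$-i\,e^{-isv_\Lambda}\big(\mathcal G_\Lambda-1_{s<s'}\big)e^{is'v_\Lambda}.$$
Its blocks, which are operators on $L^2[0,1]$, therefore obey
$$\|G_\Lambda(n,m)\|\le Ce^{-|n-m|}+C\sum_{n',m'}e^{-|n-n'|-|m-m'|}|\mathcal G_\Lambda(n',m')|.\tag{6}$$
By (3), $\mathbb E\|G_\Lambda(n,m)\|^{1/2}\le C$. Let $\Gamma_\Lambda$ be the norm of the block that joins the two ends of $\Lambda$.

*One box.* We claim that $\mathbb E\,\Gamma_\Lambda^{1/16}$ can be made arbitrarily small. Fix $\delta>0$. Averaging over $L\in[\delta/\varepsilon,2\delta/\varepsilon]$ and using Lemma 2, choose $L=L(\varepsilon)$ so that $\mathcal G_\varepsilon(\pm L+i,m)\to0$ in probability for all fixed $i,m$.

Take $\Lambda=[-L,L]$ and cut its two boundary bonds. The change in $U$ decays exponentially away from the ends of $\Lambda$. The resolvent identity, (3) and the Cauchy–Schwarz inequality give
$$\mathbb E\,|(1-e^{-\varepsilon}U_\Lambda)^{-1}(-L+i,m)|^{1/8}\to0 .$$
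Setting $\varepsilon=0$ changes the entry $(n,m)$ by at most $C\varepsilon\|\mathcal G_\Lambda^*\delta_n\|\,\|\mathcal G_\Lambda\delta_m\|$.

Now $\|\mathcal G_\Lambda\delta_m\|^2=\sum_jw_j|1-z_j|^{-2}$, with $2L+1$ terms and $\sum w_j=1$. Discard the arcs of $x$ where $|1-z_j|<(w_j/\lambda L)^{1/2}$, and apply Chebyshev's inequality on the rest. This shows that the sum exceeds $\lambda L$ with probability at most $C\lambda^{-1/2}$. So the change in the entry has a moment of order $1/8$ that is at most $C(\varepsilon L)^{1/8}$. By (6),
$$\mathbb E\|G_\Lambda(-L,0)\|^{1/8}\le C\delta^{1/8}+o(1).$$
The identity $G_\Lambda(-L,L)=a\,G_\Lambda(-L,0)\,G_{[1,L]}(1,L)$ proves the claim.

By (3) and uniform integrability, $\mathbb E\,\Gamma_\Lambda^{1/16}$ is continuous in $T$. Hence finitely many lengths $L$ serve all periods.

*A chain of boxes.* Let $I$, starting at the site $1$, consist of $\ell$ translates $B_j$ of such a box, separated by single sites $c_j$. Let $I_j$ be the part of $I$ that begins with $B_j$. The resolvent identity gives
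$$\Gamma_{I_j}\le\Gamma_{B_j}\,a^2\|G_{I_j}(c_j,c_j)\|\,\Gamma_{I_{j+1}}.$$
Thus, for any $\eta>0$,
$$\ln\Gamma_I\le F:=\sum_{j\le\ell}\ln(\Gamma_{B_j}+\eta)+\sum_{j<\ell}\ln\big(1+a^2\|G_{I_j}(c_j,c_j)\|\big).$$
Each term of the second sum has a mean bounded independently of the box. We may therefore fix the box and a small $\eta$ so that $\mathbb EF\le-3\ell$. Since $F\ge\ell\ln\eta$, the event $F\le-2\ell$ has probability at least $1/|\ln\eta|$.

Outside an event of probability $C/\ell$, all the resolvents $\mathcal G_{B_j},\mathcal G_{I_j}$ have norm at most $\ell^3$. Choose a point $(x,y)$ with both properties. Moving it by $\ell^{-8}$ changes each truncated $U$ by $O(\ell^{-7})$, each $G$ by $O(1/\ell)$, and $F$ by $O(1)$. So for every $T$ and all large $\ell$ there is a disc of radius $\ell^{-8}$ on which $\Gamma_I\le e^{-\ell}$.

*The barrier.* Take $\ell=\lceil\ln^2M\rceil$. Seen from the site $n$, the equation $U\psi=e^{ix}\psi$ for the rotor has the parameters $(x+Tn^2/2,\,Tn)$. We apply the quantitative form of Weyl's theorem [14, Thm. 2.9]. If this sequence misses a disc of radius $\ell^{-8}$ for $N/2$ consecutive $n$, then $jT/2\pi$ lies within $\ell^C/N$ of an integer for some $1\le j\le\ell^C$. This is the first alternative.

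Otherwise, for every $x$, our interval contains a box $I=[l,r]$ with $\Gamma_I\le e^{-\ell}$. The function $\Psi(s)=e^{-isv}\psi$ solves $K\Psi=0$. Define $\Psi^-$ to be $\Psi$ for $m<l$, to be $aG_I(\cdot,l)\Psi_{l-1}$ on $I$, and to be zero for $m>r$. Then $K\Psi^-$ has only two nonzero components,
$$a^2G_I(l,r)\Psi_{r+1}\ \text{ at } l-1,\qquad -a^2G_I(r,l)\Psi_{l-1}\ \text{ at } r+1.$$
By Duhamel's formula, $\psi^-=\Psi^-(0)$ satisfies $\|(U-z)\psi^-\|\le\|K\Psi^-\|\le CM^{10}e^{-\ell}\|\psi\|_*$. ∎

### 4.4 Barriers in the Vicinity of a Resonance

The next lemma supplies barriers down to detunings of order $M^{-2}$. The summability of its constants is what allows the resonances to be added up.

**Lemma 4.** *There are numbers $w(p/q)\ge A_\pm(p/q)$, equal to $100q^{-3}$ for all large $q$, with the following property. If $M$ is large,*
$$q\le\ln^{C_1}M\qquad\text{and}\qquad w(p/q)M^{-2}\le|\kappa|\le M^{-1/2},$$
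*then $[1,M]$ contains two disjoint barriers of strength $O(M^{-\infty})$.*

*Proof. Weak resonances.* Let $q$ be large, and let $W$ be the resonant Floquet operator. Apply Lemma 3 to $T=4\pi p/q$, with $M=q$ and $N=q^2$. The first alternative fails, since $|p/q-p'/q'|\ge1/qq'$.

Each point $z$ of the bands carries a Bloch wave of periodic modulus. Cut this wave at two barriers that enclose a full period. After normalization we obtain a unit vector supported in $[1,3q^2]$ with $\|(W-z)\varphi\|\le\eta=O(q^{-\infty})$. Two such vectors overlap by at most $2\eta/|z-z'|$. Counting dimensions, we find that the spectrum is covered by $3q^2$ arcs of length $O(q^{-\infty})$.

This has two consequences. First, $A_\pm$ does not exceed the largest bandwidth, so $A_\pm=O(q^{-\infty})$. Second, every arc of length $q^{-3}$ contains a point at distance at least $g=q^{-6}$ from the spectrum.

Now switch on the detuning, and put $m_*=(q^3|\kappa|)^{-1/2}\le M/10$. The equation reads
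$$(W-z_{\hat m})\psi=0,\qquad z_m=ze^{i\kappa m^2/2}.$$
On each of the intervals $[2m_*,3m_*]$ and $[6m_*,7m_*]$, the point $z_m$ sweeps an arc longer than $q^{-3}$, in steps much smaller than $g$. So each contains a site $m_0$ with $z_{m_0}$ at distance at least $g/2$ from the spectrum. Moreover, $|z_m-z_{m_0}|\le g/4$ on the window
$$|m-m_0|\le n=c\,q^{-9/2}|\kappa|^{-1/2},\qquad M^{1/5}\le n\le m_* .$$

Replace $z_m$ by $z_{m_0}$ outside the window. The resulting operator has an inverse of norm at most $4/g$. By the Combes–Thomas estimate [15], the entries of this inverse are at most $Cg^{-1}e^{-cg|m-m'|}$. Hence $\psi$ is $O(M^{-\infty})\|\psi\|_*$ on the middle half of the window, and a sharp cut at $m_0$ works. The two barriers are $[m_*,4m_*]$ and $[5m_*,8m_*]$.

*Strong resonances.* Finitely many resonances remain, and for each we use the enlarged space. Define
$$(\operatorname{Op}(\chi)\psi)(m)=\int\chi(\theta,hm)\,\psi(\theta)\,e^{-im\theta}\,\frac{d\theta}{2\pi}.$$
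By (1), $U=\operatorname{Op}(u)$ with $u=e^{-i\xi^2/2}W(\theta)$. We use the standard semiclassical calculus [16]. Only bounded $\xi$ will matter, so the growth of the derivatives of $u$ is harmless, and remainders are $O(h^\infty)$ in polynomially weighted norms as well.

Let $\chi$ be a smooth scalar symbol with compactly supported gradient, and let $u-z$ be invertible on that support. The full symbol of $[U,\operatorname{Op}(\chi)]$ lives on the same set. The elliptic parametrix then gives, for every solution,
$$\|(U-z)\operatorname{Op}(\chi)\psi\|=O(h^\infty)\|\psi\|_* .\tag{7}$$

Take $\phi=(\epsilon_Q+\epsilon_1+2\pi)/2$, which runs inside a gap. Write $z=e^{-i\sigma}$ with $\sigma>1+\max\phi$. On the closed curve
$$\xi=\sqrt{2(\sigma-\phi(\theta))}$$
the matrix $u-z=e^{-i\xi^2/2}(W-e^{-i\phi})$ is invertible. Let $\chi$ fall from $1$ to $0$ across a thin strip around this curve. Then $\operatorname{Op}(\chi)\psi$ is a cut of $\psi$, and (7) holds uniformly when $\sigma$ ranges over an interval of length $2\pi$.

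Two well separated such intervals give two disjoint barriers in $0<\xi\le\sqrt w$, for a suitable constant $w\ge A_\pm$. It remains to note that $\sqrt w/h\le M$ and $h\le M^{-1/4}$. ∎

## 5. The Problem of Infinite Times

### 5.1 Coincidences of Levels

A barrier can be crossed by resonant tunnelling. This is rare, because levels with different kinetic energies move at different speeds as $T$ varies.

Let $I$ be a finite set of sites, in the original or the enlarged space. Let $D$ bound both the dimension of $\ell^2(I)$ and $m^2/2$ on $I$. Call $T$ *degenerate* for $(I,D)$ if, for some $z$ on the unit circle, two unit vectors $\varphi,\varphi'\in\ell^2(I)$ satisfy
$$\|(U-z)\varphi\|,\ \|(U-z)\varphi'\|\le D^{-10},\qquad \langle\varphi,\tfrac12\hat m^2\varphi\rangle-\langle\varphi',\tfrac12\hat m^2\varphi'\rangle\ge\tfrac12 .$$

**Lemma 5.** *The degenerate periods in an interval of length $4\pi$ have measure at most $CD^{-2}$.*

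*Proof.* Put $\Psi=\varphi\otimes\bar\varphi'$ and $B=\frac12(\hat m^2\otimes1-1\otimes\hat m^2)$. Then $\langle\Psi,B\Psi\rangle\ge\frac12$. Also $U\otimes\bar U=e^{-iTB}\mathcal U$ with $\mathcal U$ unitary and independent of $T$, so
$$\|\mathcal U\Psi-e^{iTB}\Psi\|\le2D^{-10}.$$
For two degenerate periods this gives $|\langle\Psi_1,(e^{i(T_2-T_1)B}-1)\Psi_2\rangle|\le4D^{-10}$. By Taylor's formula,
$$|\langle\Psi_1,B\Psi_2\rangle|\le\frac{4D^{-10}}{|T_2-T_1|}+\tfrac12D^2|T_2-T_1| .$$
Suppose that an interval of length $D^{-4}/2$ contains $D^2+1$ degenerate periods at mutual distances at least $32D^{-8}$. The off-diagonal entries of the matrix $\langle\Psi_i,B\Psi_j\rangle$ are then at most $\frac38D^{-2}$. The matrix is diagonally dominant, hence invertible, although its rank is at most $D^2$. So the degenerate periods in that interval are covered by $D^2$ intervals of length $64D^{-8}$. ∎

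### 5.2 Confinement

Let $M$ be a large power of two. Let $\mathcal R_M$ be the union of the arcs
$$|T-4\pi p/q|\le w(p/q)M^{-2},\qquad q\le\ln^{C_1}M .$$
Let $\mathcal E_M$ be the set of periods for which, at some power of two $M'\ge M$ and with $N=M'^5$, one of the following holds:

- the first alternative of Lemma 3 for $(M',N)$;
- degeneracy for $I=[-101N,101N]$ and $D=M'^{11}$.

By Lemma 5 and $\sum_{p/q}w(p/q)<\infty$, in one period we have
$$\operatorname{mes}\mathcal R_M\le CM^{-2},\qquad \operatorname{mes}\mathcal E_M\le CM^{-4}.\tag{8}$$

**Lemma 6.** *If $T\notin\mathcal R_M\cup\mathcal E_M$, then $U$ has an orthonormal eigenbasis $\psi_j$, and*
$$\sum_j|\psi_j(0)|\,\|\hat m\,1_{|\hat m|>M}\,\psi_j\|=O(M^{-\infty}).\tag{9}$$
*In particular, $\sup_tE(t)\le M^2$.*

*Proof.* Let $\psi$ be a solution and $M'\ge M$. By Lemma 3 the intervals $[N,2N)$, $[2N,3N)$, $[100N,101N)$ and their mirror images are barriers. Let $\varphi'$ be $\psi$ cut between the two innermost ones. Let $\varphi$ be $\psi$ cut between the second and third ones, on both sides.

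Both vectors solve the equation up to $O(M'^{-\infty})\|\psi\|_*$. On their supports the values of $m^2/2$ differ by at least $\frac12$. Since $T$ is not degenerate, one of them has norm $O(M'^{-\infty})\|\psi\|_*$. Hence
$$\|1_{|\hat m|<N}\psi\|\;\|1_{3N\le|\hat m|<100N}\psi\|=O(M'^{-\infty})\|\psi\|_*^2 .\tag{10}$$

At the first scale $M'=M$ we can put the first two barriers inside $[1,M]$. They come from Lemma 3 with windows of length $M^{2/3}$, unless its first alternative holds. In that case they come from Lemma 4, because $T\notin\mathcal R_M$. The same argument gives
$$|\psi(0)|\;\|1_{M<|\hat m|<100M^5}\psi\|=O(M^{-\infty})\|\psi\|_*^2 .\tag{11}$$

The annuli in (10) and (11) cover all $|m|>M$. By (10), every solution is square summable. By the generalized eigenfunction expansion [17], spectrally almost every $z$ has a nonzero solution, so the spectrum is pure point. Summing (10) and (11) over the scales and using $\sum_j\|\psi_j\|_*^2=\sum_m(1+m^2)^{-1}$, we obtain (9). ∎

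Together with (8), this proves part 1 of the theorem. It also shows that $\bar E_\infty=\lim\bar E_t$ exists for almost every $T$.

### 5.3 Height of the Plateau

**Lemma 7.** *For each resonance, $|\kappa|\bar E_t\to A_\pm$ as $\kappa\to\pm0$ in a set of density one and $t\sqrt{|\kappa|}\to\infty$. The value $t=\infty$ is allowed.*

*Proof.* Choose $M$ with $wM^{-2}<\kappa\le4wM^{-2}$. For small $\kappa$ the period lies outside $\mathcal R_M$. Exclude $\mathcal E_M$, and also the periods that are degenerate in the enlarged space for $I=[-M^2,M^2]$ and $D=M^5$. This removes measure $O(\kappa^2)$ from each dyadic range of $\kappa$.

Call $\psi_j$ *relevant* if $|\psi_j(0)|\ge h$. By (9), the relevant eigenfunctions are confined to $|m|\le M\le C/h$ up to $O(h^\infty)$, so there are $O(1/h)$ of them. The other eigenfunctions carry weight at most $h^2(2M+1)+O(h^\infty)$ in $\delta_0$, which tends to zero.

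*Transport.* Let $f$ be a sequence of vectors with $\|f\|$ and $\|h\hat mf\|$ bounded. Along a subsequence it has a semiclassical measure $\nu=(\nu_\mu)$, defined by
$$\langle f,\operatorname{Op}(\chi P_\mu)f\rangle\to\int\chi\,d\nu_\mu .$$
For $\delta_0$ this is the measure $\nu^0_\mu=\|P_\mu e_0\|^2\,d\theta/2\pi$ on the circle $\xi=0$. Thus $\int b\,d\nu^0=A_+$.

We claim that $U^{\lfloor\tau/h\rfloor}f$ has the measure $\Phi^\tau_*\nu$. For smooth $F$ on the unit circle and compactly supported $\chi$, approximation by polynomials gives
$$\operatorname{Op}(\chi)F(U)=\operatorname{Op}(\chi F(u))+o(1).\tag{12}$$
If $\chi$ has small support, choose a real $F$ with $F(u)=P_\mu$ there. Put $Y=F(U)\operatorname{Op}(\chi)F(U)=\operatorname{Op}(\chi P_\mu)+o(1)$. The commutator formula and $P_\mu u^*(\partial u)P_\mu=-i(\partial H_\mu)P_\mu$ give
$$U^*YU-Y=h\operatorname{Op}(\dot\chi P_\mu)+o(h),$$
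where the dot is the derivative along the flow. Summing over the kicks yields Liouville's equation for the limit measures, which proves the claim.

*Conservation of $b$.* Put $a_j=\frac12h^2\|\hat m\psi_j\|^2$ and fix a number $\beta$. We show that a bounded combination $f$ of relevant eigenfunctions with $a_j>\beta$ has $\nu\{b<\beta\}=0$.

Take a point $x_0$ of the band $\mu$ with $b(x_0)<\beta$. Let $z_0=e^{-iH_\mu(x_0)}$, and let $\Sigma$ be the component of the level set of $H_\mu$ through $x_0$. The bands are simple and analytic, so $\Sigma$ is an isolated part of $\{\det(u-z_0)=0\}$. Choose $\chi$ equal to one near $\Sigma$, with support avoiding the rest of that set.

There is an arc $\Delta$ around $z_0$ such that, for small $h$,
$$\|\operatorname{Op}(\chi)\psi_j\|\le h^2\quad\text{for all relevant $j$ with $z_j\in\Delta$ and $a_j>\beta$}.\tag{13}$$
Suppose not. Then there is a sequence with $h\to0$ and $z_j\to z_0$ for which, by (7), the normalized vectors $\varphi\propto\operatorname{Op}(\chi)\psi_j$ solve the equation up to $O(h^\infty)$. Their measure is a probability measure carried by $\Sigma$ in the band $\mu$. It is invariant by the transport claim. Hence
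$$\tfrac12h^2\|\hat m\varphi\|^2\to b(x_0)<\beta<a_j.$$
The vectors $\varphi$ and $\psi_j$, truncated to $I$, would make $T$ degenerate. This proves (13).

By (13), the part of $f$ with $z_j\in\Delta$ has no mass near $x_0$. By (12), with $F$ supported in $\Delta$, the rest of $f$ has none there either. This proves the assertion. In the same way, combinations with $a_j\le\beta$ have $\nu\{b>\beta\}=0$.

Now take any sequence of times. Up to $o(1)$, write $U^t\delta_0=f^>+f^\le$, sorting the relevant eigenfunctions by $a_j$. The limit measure satisfies
$$\nu\{b>\beta\}\le\lim\|f^>\|^2\le\nu\{b\ge\beta\}.$$
The middle term does not depend on time, and $\beta$ is arbitrary. So $b$ has the same distribution under $\nu$ as under $\nu^0$, and $\int b\,d\nu=A_+$.

*Time average.* By (9), momenta above $C/h$ do not contribute to $h^2E$. Consider a block of $\tau/h$ kicks that starts at any time. Along a subsequence, the average of $h^2E$ over the block tends to
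$$\int\Big(\frac1\tau\int_0^\tau\frac{\xi^2}2\circ\Phi^s\,ds\Big)d\nu .$$
By the uniform convergence shown in sec. 2, this differs from $A_+$ by an amount that tends to zero as $\tau\to\infty$, independently of $\nu$. Dividing $[0,t)$ into such blocks proves the lemma. ∎

### 5.4 The Sum over Resonances

The sum $S(J)$ converges because $A_\pm\le w$. For odd $q$ the resonance is primitive, so no band is flat [7, Thm. 1] and $A_\pm>0$. Such resonances are dense, hence $S(J)>0$.

Let $\lambda\to\infty$ and $t^2/\lambda\to\infty$, and choose $M$ with $M^2\le\lambda<4M^2$. By Lemma 6, the set $\{\bar E_t>\lambda\}$ lies in $\mathcal R_M\cup\mathcal E_M$. Fix $q_1$. The set $\mathcal E_M$ and the arcs with $q>q_1$ contribute measure at most
$$\frac1\lambda\Big(C\sum_{q>q_1}q^{-2}+o(1)\Big).$$

The remaining arcs lie in the regions $\kappa=s/\lambda$, $|s|\le4w(p/q)$. For large $\lambda$ these are disjoint, and each lies either inside $J$ or outside it. For $s\neq0$ we have $t\sqrt{|\kappa|}\to\infty$. By Lemma 7, $\bar E_t/\lambda$ converges in measure to $A_\pm/|s|$. Since $A_\pm\le w$, the resonance contributes $(A_++A_-+o(1))/\lambda$. Letting $q_1\to\infty$ proves part 2.

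Finally,
$$\int_J\bar E_t\,dT=\int_0^{k^2t^2/2}\operatorname{mes}\{T\in J:\ \bar E_t>\lambda\}\,d\lambda .$$
For large $\lambda_0$, part 2 says that the integrand is $S(J)/\lambda$ up to an arbitrarily small relative error on $\lambda_0\le\lambda\le t^2/\lambda_0$. By part 1, the rest of the integral is bounded independently of $t$. This proves part 3. ∎

## 6. Summary

Each quantum resonance is surrounded by a peak $A_\pm/|\kappa|$ of the saturation energy, whose height is given by the classical formula (2). At time $t$ the peak is cut off at $|\kappa|\sim t^{-2}$, so its area is $2(A_++A_-)\ln t$ to leading order. The theorem states that these areas may be added over all orders, and that nothing else contributes at this order. Periods at which distant levels coincide are too rare to matter. The mean saturation energy is thus infinite on every interval of periods, although the energy is bounded at almost every single period.

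Two questions remain open. We have excluded the countable set of kick strengths at which two bands of some resonance touch. Also, the constants in sec. 4.3 come from a compactness argument, so we have no estimate, in terms of $k$, of the time at which the logarithmic law sets in.

## References

1. G. Casati, B. V. Chirikov, F. M. Izrailev and J. Ford, Lect. Notes Phys. **93**, 334 (1979).
2. S. Fishman, D. R. Grempel and R. E. Prange, Phys. Rev. Lett. **49**, 509 (1982).
3. F. M. Izrailev and D. L. Shepelyansky, Theor. Math. Phys. **43**, 553 (1980).
4. V. V. Sokolov, O. V. Zhirov, D. Alonso and G. Casati, *Quantum resonances and regularity islands in quantum maps*, arXiv:chao-dyn/9912009.
5. S. Wimberger, I. Guarneri and S. Fishman, Nonlinearity **16**, 1381 (2003).
6. I. Guarneri and L. Rebuzzini, Phys. Rev. Lett. **100**, 234103 (2008); L. Rebuzzini, I. Guarneri and R. Artuso, arXiv:0811.1156. See also Z. Zou and J. Wang, arXiv:2401.15823.
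7. I. Guarneri, *On the spectrum of the resonant quantum kicked rotor*, arXiv:0902.3896.
8. J. Bourgain, Ann. of Math. **156**, 249 (2002). See also S. Jitomirskaya, arXiv:math-ph/0304044, sec. 8.
9. Y. Shi and L. Wen, *All coupling Anderson localization in the quantum kicked rotor model*, arXiv:2611.18320.
10. M. Herman, Comment. Math. Helv. **58**, 453 (1983).
11. S. Kotani, in *Stochastic Analysis*, ed. K. Itô (North-Holland, 1984), p. 225.
12. P. L. Duren, *Theory of $H^p$ Spaces* (Academic Press, 1970).
13. B. Simon, *Trace Ideals and Their Applications*, 2nd ed. (AMS, 2005).
14. B. Green and T. Tao, Ann. of Math. **175**, 465 (2012).
15. J.-M. Combes and L. Thomas, Commun. Math. Phys. **34**, 251 (1973).
16. M. Zworski, *Semiclassical Analysis* (AMS, 2012), chs. 4 and 5.
17. Yu. M. Berezanskii, *Expansions in Eigenfunctions of Selfadjoint Operators* (AMS, 1968).
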